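# Oil and water: the limit shape and its fluctuations via random walk local time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u_n$ be the odometer of the oil and water model on $\mathbb Z^d$, started from $n$ particles of each type at the origin. We prove in every dimension the scaling limit conjectured by Candellero, Ganguly, Hoffman and Levine. For $d\ge2$ the sites that fire form a Euclidean ball up to an error between $c\log n$ and $(\log n)^5$. For $d=1$ we obtain Gaussian limits for the odometer and the extreme particles, and confirm the predicted fluctuation exponent $7/6$.

## 1. Introduction and main results

Let $\mathcal E$ be the set of the $2d$ unit vectors of $\mathbb Z^d$. Attach to each site $x$ a stack of instructions $X^{(1)}_i(x),X^{(2)}_i(x)$, $i=1,2,\ldots$, all independent and uniform on $\mathcal E$. Place $n$ oil particles (type 1) and $n$ water particles (type 2) at the origin. The $i$-th *firing* of $x$ moves one particle of type $j$ from $x$ to $x+X_i^{(j)}(x)$, for $j=1,2$. When each site $x$ has fired $v(x)$ times, the number of particles of type $j$ at $x$ is
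$$\eta_j^v(x)=n\delta_0(x)-v(x)+\sum_{e\in\mathcal E}\#\{i\le v(x-e):X^{(j)}_i(x-e)=e\}.\tag{1.1}$$
The number of pairs is $p^v=\min(\eta_1^v,\eta_2^v)$, and firing $x$ is *legal* if $p^v(x)\ge1$. Legal firings are made as long as possible. The total number $u_n(x)$ of firings of $x$ does not depend on their order, and $u_n$ is called the *odometer*.

Bond and Levine [2] introduced this model as an abelian network that is genuinely of two types. Candellero, Ganguly, Hoffman and Levine [3] proved the following two results.

**Theorem A.** *Let $d=1$. With probability tending to one, $u_n\le Cn^{4/3}$ everywhere and $u_n(x)\ge cn^{4/3}$ for $|x|\le cn^{1/3}$. Moreover, for each $\varepsilon>0$, all but $o(n)$ particles stop within distance $n^{1/3+\varepsilon}$ of the origin.*

**Theorem B.** *Let $d=1$. Assume the conjecture of [3] that $n^{-4/3}u_n(\lfloor an^{1/3}\rfloor)$ has a non-random, sufficiently regular limit. Then this limit is $\frac1{72\pi}\big((18\pi)^{1/3}-|a|\big)_+^4$.*

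Four questions were left open in [3].

1. Does the limit in Theorem B exist?
2. Is the position of the rightmost particle, divided by $n^{1/3}$, tight? Does it tend to $(18\pi)^{1/3}$?
3. Is the standard deviation of the odometer in the bulk of order $n^{7/6}$?
4. For $d\ge2$, is there a rotationally symmetric limit, with distances of order $n^{1/(d+2)}$ and odometer of order $n^{4/(d+2)}$?

Candellero, Stauffer and Taggi [4] later showed that the model with a homogeneous initial configuration fixates at every density. We know of no earlier answer to the four questions. We answer all of them affirmatively.

Put $\kappa=\sqrt{(2d-1)/(2d\pi)}$. Let $w$ be the solution of
$$\mathcal Lw:=\frac1{2d}\Big(w''+\frac{d-1}r\,w'\Big)=\kappa\sqrt w,\qquad r>0,\tag{1.2}$$
constructed in Lemma 3.3. It is positive on $(0,1)$ and zero on $[1,\infty)$. Define
$$\mu=\kappa\int_{\mathbb R^d}\sqrt{w(|z|)}\,dz,\qquad L=(n/\mu)^{1/(d+2)},\qquad W_R(r)=R^4w(r/R),\qquad\lambda=\log n.$$
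For $d=1$ we have $w(r)=(1-r)_+^4/(72\pi)$ and $L=(18\pi n)^{1/3}$.

An event holds *with overwhelming probability* (w.o.p.) if its probability is $1-O(n^{-A})$ for every $A$. Such events occur almost surely for all large $n$. Our estimates of this kind are uniform in their parameters, so polynomially many of them may be used together. Constants $c,C$ depend only on $d$, and $n$ is assumed large.

**Theorem 1.1.** *In every dimension the process stops almost surely. If $d=1$, then w.o.p.*
$$\sup_x\big|u_n(x)^{1/4}-W_L(|x|)^{1/4}\big|\le C\lambda^2L^{1/2}.$$
*If $d\ge2$ and $\varepsilon>0$, then w.o.p.*
$$\sup_{|x|\ge\varepsilon L}\big|u_n(x)^{1/4}-W_L(|x|)^{1/4}\big|\le C_\varepsilon\lambda^3 .$$

Let $R^{\rm in}_n=\min\{|x|:u_n(x)=0\}$ and $R_n^{\rm out}=\max\{|x|:u_n(x)>0\}$.

**Theorem 1.2.** *If $d\ge2$, then w.o.p.*
$$R_n^{\rm in}\ge L-C(\log n)^3,\qquad R_n^{\rm out}\le L+(\log n)^5,\qquad R_n^{\rm out}-R_n^{\rm in}\ge c\log n .$$

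This is a two-type counterpart of the roundness theorems for internal diffusion limited aggregation [1], [7]. We do not claim that the exponents 3 and 5 are optimal.

For $d=1$, let $A_n^+$ and $-A_n^-$ be the final positions of the rightmost and leftmost particles. Put
$$\sigma^2=\frac13-\frac{3-\sqrt3}{2\pi},\qquad
\varphi(a)=\begin{cases}(1-a)^3,&0\le a\le1,\\ \frac65(1+a)^{-2}-\frac15(1+a)^3,&-1<a\le0,\end{cases}$$
and $\mathcal G(a,b)=\frac13\varphi(a\vee b)\,\varphi(-(a\wedge b))$. With a standard Wiener process $B$ on $[-1,1]$, started from zero at $-1$, define
$$Z(a)=\frac{\sigma}{\sqrt{72\pi}}\int_{-1}^1\mathcal G(a,b)(1-|b|)^2\,dB(b),\qquad
\Theta_\pm=\sigma\sqrt{\frac\pi2}\int_{-1}^1\varphi(\mp b)(1-|b|)^2\,dB(b).\tag{1.3}$$

**Theorem 1.3.** *If $d=1$, then*
$$\left(\Big\{\frac{u_n(\lfloor aL\rfloor)-L^4w(|a|)}{L^{7/2}}\Big\}_{|a|\le1},\ \frac{A_n^+-L}{L^{1/2}},\ \frac{A_n^--L}{L^{1/2}}\right)\to_d(Z,\Theta_+,\Theta_-),$$
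*with the uniform topology in the first coordinate.*

The proofs rest on an identity involving random walk local times. A *procedure* is a sequence of firings, not necessarily legal, in which the next site and the decision to stop are determined by the instructions already used. Let $v_t$ be its odometer after $t$ firings, and write
$$U_t(x)=\sum_{e\in\mathcal E}v_t(x+e),\qquad D_t=\eta_1^{v_t}-\eta_2^{v_t},\qquad \gamma=\frac{2d-1}{4d^2},$$
$$\Delta f(x)=\frac1{2d}\sum_{e\in\mathcal E}f(x+e)-f(x).$$

**Proposition 1.1.** *For every procedure there are, on an enlarged probability space, random walks $S_x$, $x\in\mathbb Z^d$, such that $D_t(x)=S_x(U_t(x))$. They start at zero and have steps $1,-1,0$ with probabilities $\gamma,\gamma,1-2\gamma$. The walks indexed by any one coset of $3\mathbb Z^d$ are independent. Their local times $\xi_x(k)=\#\{0\le i<k:S_x(i)=0\}$ satisfy*
$$\Delta v_t(x)+n\delta_0(x)=p^{v_t}(x)+\gamma\,\xi_x(U_t(x))-M_t(x).\tag{1.4}$$
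*Here $M_t(x)$ is a martingale in the filtration of the procedure. It starts at zero, changes only when a neighbour of $x$ fires, and then changes by at most one.*

The local times in (1.4) are read at random clocks that depend on the walks themselves. Csáki, Csörgő, Földes and Révész [5] met this difficulty when approximating random walk local time by a Wiener sheet. They express the local time through independent sequences attached to the sites, freeze the clocks at deterministic values, and control the error through a rough bound on the clocks. We use their idea twice. In Section 4 the clocks are frozen along a barrier. In Section 5 they are frozen just below the limit profile, and the frozen field produces the Wiener process in (1.3).

The observation that pairs are lost through sites with equal amounts of oil and water is from [3] and is also central in [4]. Our comparison argument is a discrete form of the perturbed test function method of Evans [6].

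Section 2 gives consequences of the theorems, and Section 3 contains the tools. Theorems 1.1 and 1.2 are proved in Section 4, and Theorem 1.3 in Section 5.

## 2. Consequences

### 2.1. The scaling limit

Put $R_*=\mu^{-1/(d+2)}$ and $w_*(z)=W_{R_*}(|z|)$. By (1.2) and (3.7) below, this function solves
$$\frac1{2d}\nabla^2w_*=\kappa\sqrt{w_*}-\delta_0$$
in the sense of distributions on $\mathbb R^d$. The next result answers Questions 1 and 4.

**Corollary 2.1.** *Almost surely,*
$$n^{-4/(d+2)}u_n(\lfloor n^{1/(d+2)}z\rfloor)\to w_*(z)$$
*uniformly outside each neighbourhood of the origin, and uniformly on $\mathbb R$ if $d=1$. For $j=1,2$, the measures $n^{-1}\sum_x\eta_j^{u_n}(x)\delta_{x/L}$ converge weakly, almost surely, to the probability measure with density $\kappa\mu^{-1}\sqrt{w(|z|)}$.*

**Proof.** The first assertion follows from Theorem 1.1. For the second, let $\phi$ be smooth with compact support. Along a legal procedure, $\sum_x\phi(x/L)(\eta_j^{v_t}-n\delta_0-\Delta v_t)(x)$ is a martingale with bounded increments.

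By Section 4.4 and (3.3), w.o.p. there are $O(L^{d+4})$ firings, of which $O(\varepsilon L^{d+4})$ take place in $\{|x|<\varepsilon L\}$. By Azuma's inequality the final value of the martingale is $O(\lambda L^{(d+4)/2})=o(n)$. Summation by parts now gives
$$\frac1n\sum_x\phi(x/L)\eta_j^{u_n}(x)\to\phi(0)+\frac1{2d\mu}\int w\,\nabla^2\phi=\frac\kappa\mu\int\phi\sqrt w.\qquad\Box$$

### 2.2. The variance and the extreme particles

The following answers Questions 2 and 3.

**Corollary 2.2.** *Let $d=1$. Then $A_n^\pm/n^{1/3}\to(18\pi)^{1/3}$ almost surely. The variables $(A_n^\pm-L)/\sqrt L$ are asymptotically jointly normal, with mean zero, variance $8\pi\sigma^2/11$ and correlation $1/4$. For $|a|<1$,*
$$\operatorname{Var}u_n(\lfloor aL\rfloor)\sim(18\pi n)^{7/3}\,EZ(a)^2 .$$
*Here $EZ(a)^2>0$, and $EZ(0)^2=\sigma^2/(3564\pi)$.*

**Proof.** The almost sure limit follows from (5.10). The covariances follow from (1.3), since the integrals over $[0,1]$ of $(6-s^5)^2/25$, $s^{10}$ and $s^5(6-s^5)/5$ are $15/11$, $1/11$ and $2/11$.

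It remains to prove uniform integrability. For $k\ge n$, Lemma 3.1 and Theorem 1.1 give $P(\max u_n>Ck^{4/3})=O(k^{-A})$ for every $A$. Thus each moment of $\max u_n$ grows at most polynomially, and the exceptional events of Section 5 contribute $o(1)$ to fourth moments. By (5.3), (5.7) and (5.8), the normalized odometer in Theorem 1.3 therefore has a bounded fourth moment. $\Box$

## 3. Preliminaries

We begin with the least action principle of [2].

**Lemma 3.1.** *If $p^{v^*}\le0$ everywhere, then legal firings started from an odometer $v\le v^*$ keep the odometer at most $v^*$.*

**Proof.** If $v\le v^*$ and $v(x)=v^*(x)$, then (1.1) gives $p^v(x)\le p^{v^*}(x)\le0$, so $x$ cannot fire. $\Box$

In particular, if one legal procedure ends with no pair left, then every maximal legal procedure ends with the same odometer. Also, $u_n\le u_k$ for $n\le k$.

**Proof of Proposition 1.1.** A firing of $x$ lowers $p(x)$ by one and leaves $D(x)$ unchanged. A firing of a neighbour sends oil and water to $x$ independently, each with probability $1/(2d)$. Given the past, the resulting increment of $D(x)$ has the stated step distribution. These increments define $S_x$. If there are only finitely many, we append independent ones.

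At such a firing, $p(x)$ increases by zero or one. The conditional probability of an increase is $1/(2d)$ if $D(x)\ne0$, and $1/(2d)^2=1/(2d)-\gamma$ if $D(x)=0$. So (1.4) is the Doob decomposition of $p^{v_t}(x)$.

Distinct sites of one coset have no common neighbour, so each firing advances at most one of their walks. Prescribe finitely many initial steps of finitely many of these walks. Over the prescribed steps made by time $t$, take the product of the ratios
$$\frac{1\{\text{the step has its prescribed value}\}}{\text{probability of that value}}.$$
This product is a bounded martingale of mean one. Letting $t\to\infty$ and including the appended steps shows that the joint probability factorizes. $\Box$

The local limit theorem gives $P(S_x(i)=0)=(4\pi\gamma i)^{-1/2}+O(i^{-3/2})$. Hence
$$m(k):=\gamma E\xi_x(k)=\kappa\sqrt{k/(2d)}+O(1).\tag{3.1}$$

**Lemma 3.2.** *Fix a procedure, a finitely supported function $\phi$, and nonnegative integers $t_0,k_x,l_x$. Put $\Sigma=(\sum_x\phi(x)^2l_x)^{1/2}$. With probability at least $1-Ce^{-c\lambda^2}$,*
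$$\Big|\sum_x\phi(x)\big[\gamma\xi_x(k_x+l_x)-\gamma\xi_x(k_x)-m(k_x+l_x)+m(k_x)\big]\Big|\le\lambda\Sigma,$$
*and*
$$\Big|\sum_x\phi(x)\big[M_t(x)-M_{t_0}(x)\big]\Big|\le\lambda\Sigma$$
*for all $t\ge t_0$ such that $U_t(x)-U_{t_0}(x)\le l_x$ on the support of $\phi$.*

**Proof.** The first return time $T$ of $S_x$ to zero satisfies $Ee^{-\theta T}\le e^{-c\sqrt\theta}$ for $0\le\theta\le1$. Therefore $P(\xi_x(l)>j)\le e^{\theta l-cj\sqrt\theta}$, and optimizing gives the bound $e^{-c'j^2/l}$. By the strong Markov property, $\xi_x(k+l)-\xi_x(k)$ is stochastically at most $\xi_x(l)$. It is thus sub-Gaussian on the scale $\sqrt l$. The first inequality follows by summing separately over the $3^d$ cosets.

If the $i$-th firing is at $y$, it changes $\sum\phi M$ by at most the predictable quantity $d_i=\sum_e|\phi(y+e)|$. At the times considered, $\sum_{t_0<i\le t}d_i^2\le2d\Sigma^2$. The second inequality follows from the maximal inequality for the supermartingales
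$$\exp\Big(\theta\sum_x\phi(x)[M_t(x)-M_{t_0}(x)]-\frac{\theta^2}2\sum_{t_0<i\le t}d_i^2\Big).\qquad\Box$$

**Lemma 3.3.** *Equation (1.2) has a unique $C^2$ solution that is positive on $(0,1)$, vanishes on $[1,\infty)$, and is comparable to $(1-r)^4$ as $r\uparrow1$. It is nonincreasing, $\mu$ is finite, and*
$$\frac1{2d}w'^2\ge\frac43\kappa w^{3/2},\tag{3.2}$$
*with equality if $d=1$. Furthermore,*
$$\begin{aligned}&w\asymp(1-r)^4,&&|w'|\asymp(1-r)^3&&\text{on }[1/2,1],\\ &w\asymp\int_r^1y^{1-d}dy,&&|w'|\asymp r^{1-d}&&\text{on }(0,1/2].\end{aligned}\tag{3.3}$$

**Proof.** The equation is equivalent to
$$w(r)=2d\kappa\int_r^1\Big(z^{d-1}\int_r^zy^{1-d}dy\Big)\sqrt{w(z)}\,dz .$$
On any interval $[\varepsilon,1)$ the kernel is comparable to $z-r$. The right side therefore preserves the class of continuous functions comparable to $(1-r)^4$. It contracts the complete metric $\sup|\log(f/\tilde f)|$ by the factor $1/2$ (compare [10]). This proves existence and uniqueness.

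Let $Q(r)=-r^{d-1}w'(r)=2d\kappa\int_r^1z^{d-1}\sqrt{w(z)}\,dz$. For $z\ge r$ we have $w(z)\le Q(r)\int_z^1y^{1-d}dy$, which gives $Q(r)\le C\sqrt{Q(r)}$. So $Q$ is bounded, $\mu<\infty$, and (3.3) follows. Finally $w''\ge2d\kappa\sqrt w$, with equality if $d=1$. Multiplying by $-w'$ and integrating over $[r,1]$ gives (3.2). $\Box$

It follows from (3.3) that
$$0\le\partial_RW_R(r)^{1/4}\le C\big(1+W_R(r)^{1/4}/R\big)\qquad(R\ne r).\tag{3.4}$$

We transfer radial functions to the lattice through the Green function. Let $g$ be the Green function of simple random walk if $d\ge3$, and minus its potential kernel if $d\le2$. Then $\Delta g=-\delta_0$, and $g$ is largest at the origin. By [8, Theorems 4.3.1 and 4.4.4],
$$g(x)=G(|x|)+O(|x|^{-d}),\qquad G'(r)=-\frac{2d}{\omega_d}r^{1-d},$$
where $\omega_d$ is the area of the unit sphere. Define $r(x)$ by $G(r(x))=g(x)$. Then $r(x)=|x|+O(1)$. For $d=1$ we have $r(x)=|x|$ exactly, and for $d\ge2$ we have $r(0)>0$. For a function $F$ of the radius, $F(x)$ will mean $F(r(x))$.

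**Lemma 3.4.** *Let $x\neq0$, and let $F$ be $C^2$ on the range of radii concerned. There are $r_e$ between $r(x)$ and $r(x+e)$, and weights $\pi_e\ge0$, such that*
$$\Delta F(x)=\sum_{e\in\mathcal E}\pi_e\,\mathcal LF(r_e),\qquad\sum_e\pi_e=1+O(1/|x|).\tag{3.5}$$
*If $d=1$, the weights sum to one. At the origin, for some $r_*$ between $r(0)$ and $r(e)$,*
$$\Delta F(0)=-F'(r_*)/G'(r_*).\tag{3.6}$$

**Proof.** Write $F=\tilde F\circ G$, so that $\mathcal LF=\tilde F''(G)G'^2/(2d)$. Expand $\tilde F(g(x+e))$ about $g(x)$. The linear terms cancel, and we obtain (3.5) with
$$\pi_e=\frac{(g(x+e)-g(x))^2}{2G'(r_e)^2}=\frac{(e\cdot x)^2}{2|x|^2}+O(1/|x|).$$
Since $g(e)=g(0)-1$, (3.6) is the mean value theorem. $\Box$

The formula for $Q$ also gives
$$\frac{W_R'(r)}{G'(r)}=\mu R^{d+2}-\kappa\int_{|z|<r}\sqrt{W_R(|z|)}\,dz .\tag{3.7}$$

Finally, let $g_{\mathcal B}$ be the Green function of simple random walk killed on leaving a lattice ball $\mathcal B$ of radius $\rho\ge2$. For $d=1$, $d=2$ and $d\ge3$ it is bounded by $C\rho$, $C\log(4\rho/(1+|x-y|))$ and $C(1+|x-y|)^{2-d}$, respectively. Consequently
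$$\sum_yg_{\mathcal B}(x,y)^2\le C\rho^{2\beta},\qquad \beta=\begin{cases}3/2,&d=1,\\1,&d\ge2.\end{cases}\tag{3.8}$$

## 4. Proof of Theorems 1.1 and 1.2

Until Section 4.5 we use the following procedure. Order the sites of $\Omega=\{|x|\le2L\}$, always fire the first legal one, and stop when there is none.

### 4.1. Comparison with frozen clocks

Let $\mathcal B=\{x:|x-x_0|<\rho\}$, where $2\le\rho\le n$. Let $\overline{\mathcal B}$ consist of $\mathcal B$ and its neighbours. Let $N\ge\rho^2$, and put
$$q=C_0\lambda\rho^\beta\sqrt N,$$
where $C_0$ is a sufficiently large constant. If $0\in\mathcal B$, assume also that $n\le q/8$.

**Lemma 4.1.** *Let $V\le N$ be a deterministic function on $\overline{\mathcal B}$. W.o.p. the following hold at every time $t$ at which $v_t\le N$ on $\overline{\mathcal B}$.*

*(a) If $\Delta V+n\delta_0\le\kappa\sqrt{(V-q)_+}-q\rho^{-2}$ in $\mathcal B$, then $v_t-V$ does not attain a nonnegative maximum over $\overline{\mathcal B}$ at $x_0$.*

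*(b) If $\Delta V+n\delta_0\ge\kappa\sqrt{(V+q)_+}+q\rho^{-2}$ and $p^{v_t}=0$ in $\mathcal B$, then $V-v_t$ does not attain a nonnegative maximum over $\overline{\mathcal B}$ at $x_0$.*

**Proof.** For (a), freeze the clocks at $k_x=\lfloor2d(V(x)-q)_+\rfloor$. Let $\chi$ vanish outside $\mathcal B$ and solve
$$\Delta\chi(x)=\gamma\xi_x(k_x)-m(k_x)-M_t(x),\qquad x\in\mathcal B.$$
Apply Lemma 3.2 with $\phi=g_{\mathcal B}(x,\cdot)$ and with $\phi=\delta_x$. By (3.1) and (3.8), w.o.p. at all the times considered,
$$|\chi(x)|,\quad|M_t(x)|,\quad\gamma\xi_x(U_t(x))\ \le\ q/8,\qquad x\in\mathcal B.$$

Suppose that $v_t-V$ has its maximum $b\ge0$ at $x_0$, and consider
$$F(x)=v_t(x)-V(x)-\chi(x)-\frac{q|x-x_0|^2}{4\rho^2}.$$
We have $F(x_0)\ge b-q/8$, whereas $F\le b-q/4$ on $\overline{\mathcal B}\setminus\mathcal B$. So $F$ has its maximum at some $x_1\in\mathcal B$, and $v_t(x_1)\ge V(x_1)-q/4$.

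Since $p^{v_t}\ge0$, (1.4) gives $\Delta v_t(x_1)\ge-q/4$. As $U_t=2d(v_t+\Delta v_t)$, we conclude that $U_t(x_1)\ge k_{x_1}$. Local time is nondecreasing, so a second use of (1.4) yields
$$\Delta v_t+n\delta_0\ge\Delta\chi+\kappa\sqrt{(V-q)_+}-C\qquad\text{at }x_1.$$
Now $\Delta|x|^2=1$ and $q\rho^{-2}\ge C_0\lambda$. Hence $\Delta F(x_1)\ge\frac34q\rho^{-2}-C>0$, which is impossible at a maximum.

For (b), define $\chi$ with $k_x=\lceil2d\min\{(V(x)+q)_+,N\}\rceil$, and take
$$F=V-v_t+\chi-\frac{q|x-x_0|^2}{4\rho^2}.$$
Its maximum is again at some $x_1\in\mathcal B$, where $v_t\le V+q/4$. Now (1.4) gives $\Delta v_t(x_1)\le q/4$, so $U_t(x_1)\le k_{x_1}$. Therefore
$$\Delta v_t+n\delta_0\le\Delta\chi+\kappa\sqrt{(V+q)_+}+C\qquad\text{at }x_1,$$
and again $\Delta F(x_1)>0$. $\Box$

### 4.2. The barriers

Let $h=C_1\lambda$ and $C_2\lambda^3\le H\le L^{2/3}$, where first $C_1$ and then $C_2$ will be chosen large. Let $R_\pm\in[L/2,2L]$ satisfy $0\le R_+-R_-\le3H$. Define
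$$\psi(Y)=\begin{cases}-hY^{7/8},&d=1,\\ hY^{3/4}\log(n^2/Y),&d\ge2,\end{cases}\qquad\psi(0)=0,$$
$$Y_+=W_{R_+}+H^4,\qquad Y_-=W_{R_-},\qquad V_\pm=Y_\pm\pm\psi(Y_\pm).$$
For $r\ge r(0)$ we have $Y_\pm\le CN_*$, where $N_*=L^4$ if $d=1$ and $N_*=n\lambda$ if $d\ge2$.

On the range $H^4/4\le Y\le CN_*$, the quantities $\psi/Y$, $\psi'$ and $Y\psi''$ tend to zero uniformly. By (3.4) there is thus a constant $C'\ge8$, depending only on $d$, such that for either sign
$$V_++1\le C'Y_\pm/2\qquad\text{wherever }Y_\pm\ge H^4/4.\tag{4.1}$$
Put $\varrho_\pm=Y_\pm^{1/4}$ if $d=1$, and $\varrho_\pm=\min(r,Y_\pm^{1/4})$ if $d\ge2$.

**Lemma 4.2.** *There are constants $c_1,r_0,C_1,C_2$ with the following property. Fix a sign and a site $x_0$ with $y^4:=Y_\pm(x_0)\ge H^4/2$, and suppose $|x_0|\ge r_0$ if $d\ge2$. Take $\rho=c_1\varrho_\pm(x_0)$ and $N=C'y^4$. Then $V_\pm\le N$ and $V_++1\le N$ on $\overline{\mathcal B}$. On $\mathcal B\setminus\{0\}$, the function $V_+$ satisfies the inequality of Lemma 4.1(a), respectively $V_--H^4$ satisfies that of Lemma 4.1(b). If $d\ge2$, then $0\notin\mathcal B$.*

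**Proof.** We omit the sign from $R,W,Y,\varrho$. We first show that, wherever $Y\ge H^4/4$ and $r\ge r(0)$,
$$\pm\big(\kappa\sqrt{V_\pm}-\mathcal LV_\pm\big)\ge ch\sqrt Y\varrho^{\beta-2}.\tag{4.2}$$
Put $\Lambda=W'^2/(2d)-\frac43\kappa W^{3/2}$. The chain rule gives
$$\mathcal LV_\pm=\kappa\sqrt W\Big(1\pm\psi'(Y)\pm\frac43W\psi''(Y)\Big)\pm\psi''(Y)\Lambda.\tag{4.3}$$
For the lower sign, $W=Y$. For the upper sign, the first term is increasing in $W\in[0,Y]$ when $Y$ is held fixed, so replacing $W$ by $Y$ gives an upper bound.

Direct differentiation shows that
$$\psi'+\frac43Y\psi''=\frac\psi{2Y}-\alpha hY^{(\beta-2)/4},$$
with $\alpha=11/48$ if $d=1$ and $\alpha=5/3$ if $d\ge2$. Also
$$\sqrt{V_\pm}=\sqrt Y\Big(1\pm\frac{\psi}{2Y}+O(\psi^2/Y^2)\Big).$$
If $C_2/C_1$ is large, the last error is at most $\frac12\alpha hY^{(\beta-2)/4}$. The left side of (4.2) is therefore at least
$$ch\sqrt Y\,Y^{(\beta-2)/4}-\psi''(Y)\Lambda .$$

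If $d=1$, then $\Lambda=0$ and (4.2) follows. If $d\ge2$, then $\Lambda\ge0$ by (3.2), and $-\psi''\ge\frac12hY^{-5/4}$. By (3.3) there is $\delta>0$ such that $\Lambda\ge cW^{7/4}/r$ for $r\le\delta R$. In this range $Y\asymp W$, so $-\psi''\Lambda\ge ch\sqrt Y/r$. For $r\ge\delta R$ we have $Y^{1/4}\le Cr$, and the first term suffices. This proves (4.2).

By (3.3), $|Y'|\le CY/\varrho$. Choose $c_1$ small and then $r_0$ large. Then $Y$ and $\varrho$ differ from their values at $x_0$ by a factor of at most two, over all radii associated with $\overline{\mathcal B}$. For $d\ge2$ we also have $|x|\ge\rho$ on $\mathcal B$, and the weights in (3.5) sum to at least $1/2$. The bounds by $N$ follow from (4.1).

The derivative of $\sqrt{V_\pm}$ on these radii is $O(y^2/\rho)$. Thus (3.5) and (4.2) give
$$\pm\big(\kappa\sqrt{V_\pm}-\Delta V_\pm\big)\ge chy^2\rho^{\beta-2}-Cy^2/\rho\qquad\text{on }\mathcal B\setminus\{0\}.$$
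The terms containing $q$ in Lemma 4.1 cost at most $Cq/y^2+q\rho^{-2}\le C\lambda y^2\rho^{\beta-2}$. They are absorbed when $C_1$ is large. Subtracting $H^4$ from $V_-$ preserves the inequality in (b). $\Box$

### 4.3. Extinction outside the ball

The upper barrier is of order $H^4$ outside the ball. The next lemma shows that so few firings cannot carry activity far.

**Lemma 4.3.** *Let $\Gamma\subset\mathbb Z^d\setminus\{0\}$ be deterministic. W.o.p. the following holds for every $t$. If $v_t\le n^2$ everywhere and $U_t\le4dH^4$ on $\Gamma$, then $v_t(x)=0$ whenever $\operatorname{dist}(x,\Gamma^c)\ge H\lambda^{7/4}$.*

**Proof.** Put $K=\lceil\lambda H^2\rceil$. Let $\tau$ be the first time at which the procedure stops, or $\max v_t>n^2$, or $|D_t(x)|\ge K$ for some $x\in\Gamma$. This stopping time is bounded.

By Hoeffding's inequality, w.o.p. $|S_x(i)|<K$ for all $i\le4dH^4$ and all $x$ adjacent to $\Omega$. On this event every time $t$ as in the statement satisfies $t\le\tau$. So it is enough to estimate $f(x)=Ev_\tau(x)$.

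For $x\in\Gamma$ we have $|D_\tau(x)|\le K$, and optional stopping gives
$$\Delta f(x)=\frac12E\big(\eta_1^{v_\tau}(x)+\eta_2^{v_\tau}(x)\big)\ge\frac12E|D_\tau(x)|\ge\frac{ED_\tau(x)^2}{2K}=\frac{\gamma}{K}EU_\tau(x).$$
Since $2d\gamma\ge1/2$, it follows that $f\le(1-\theta^2)(f+\Delta f)$ on $\Gamma$, where $\theta=(2K)^{-1/2}$.

For fixed $x$, the function $F(y)=\sum_{i=1}^d\cosh(\theta(y_i-x_i))$ satisfies the reverse inequality. The function $f$ has finite support and is at most $n^2+1$. The maximum principle gives $f\le(n^2+1)F/\inf_{\Gamma^c}F$. At the stated distance this yields
$$P(v_\tau(x)>0)\le f(x)\le Cn^2\exp(-c\lambda^{5/4}).$$
Summing over $x\in\Omega$ proves the lemma. $\Box$

### 4.4. Proof of Theorem 1.1

Take $H=\lambda^2L^{1/2}$ if $d=1$, and $H=C_2\lambda^3$ if $d\ge2$. Let $R_\pm=L\pm H$.

We first deal with the origin. At bounded radii $r\ge r(0)$ we have $\psi'(Y_\pm)=o(H/L)$, and the integral in (3.7) is $O(\sqrt{N_*})=o(nH/L)$. Hence (3.6) gives
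$$\mp\big(\Delta V_\pm(0)+n\big)\ge nH/L.\tag{4.4}$$

Let $d=1$. If a ball of Lemma 4.2 contains the origin, then $y\asymp\rho\asymp L$ and $q\asymp\lambda L^{7/2}\gg n$. Since $nH/L\gg L^2$, (4.4) supplies the inequalities of Lemma 4.1 at the origin. So that lemma applies to all these balls.

Let $d\ge2$, and let $\mathcal B_0=\{|x|<r_0\}$. On $\mathcal B_0\setminus\{0\}$, (3.5) and (4.2) give $\Delta V_+\le C\sqrt{N_*}$ and $\Delta V_-\ge0$. As long as $v_t\le V_++1$, Lemma 3.2 bounds $|M_t(x)|$ and $\xi_x(U_t(x))$ on $\mathcal B_0$ by $C\lambda\sqrt{N_*}$, w.o.p. Let $f=v_t-V_+$, or let $f=V_--v_t$ at a time when $p^{v_t}=0$. By (1.4) and (4.4),
$$\Delta f\ge(nH/L)\delta_0-C\lambda\sqrt{N_*}\qquad\text{in }\mathcal B_0.$$
We have $g_{\mathcal B_0}(x,0)\ge c$ on $\mathcal B_0$, and $n/L\ge cn^{3/4}$. Green's formula therefore gives
$$f(x)\le\max f-cnH/L+C\lambda\sqrt{N_*}<\max f,\qquad x\in\mathcal B_0.\tag{4.5}$$

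Now suppose that $v_t\le V_+$ fails at some time, and consider the first such time. Then $v_t\le V_++1$, and $v_t-V_+$ has a positive global maximum at the site $x_0$ that has just fired. W.o.p. this is excluded for all $x_0\in\Omega$ by Lemmas 4.1(a) and 4.2, together with (4.5). So the procedure stops, with odometer at most $V_+$.

Apply Lemma 4.3 to $\Gamma=\{|x|\ge R_++C\}$, on whose neighbours $V_+\le2H^4$. W.o.p. no site beyond radius $L+2H\lambda^{7/4}$ has fired. No particle has then left $\Omega$, so no pair remains anywhere, and the final odometer is $u_n$. As this has probability tending to one, Lemma 3.1 shows that the process stops almost surely for every $n$.

Next suppose that $V_--H^4-u_n$ has a positive maximum, at $x_0$. Then $Y_-(x_0)\ge H^4/2$, and $u_n\le V_+\le N$ on the corresponding ball. This is excluded by Lemmas 4.1(b) and 4.2, together with (4.5). We have shown that w.o.p.
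$$V_--H^4\le u_n\le V_+,\qquad R_n^{\rm out}\le L+2H\lambda^{7/4}.\tag{4.6}$$

For $Y\ge H^4$ in our range, $|\psi(Y)|\le CHY^{3/4}$. Taking fourth roots in (4.6), we obtain
$$W_{R_-}^{1/4}-CH\le u_n^{1/4}\le W_{R_+}^{1/4}+CH.\tag{4.7}$$
Theorem 1.1 now follows from (3.3) and (3.4). $\Box$

### 4.5. Proof of Theorem 1.2

The outer bound is contained in (4.6). The inner bound follows from (4.7), since $W_R(r)\ge c(R-r)_+^4$.

For the last assertion, fix an integer $r\in[L/2,2L]$. Let $k=\lfloor c\lambda\rfloor$, with $c$ so small that $(2d)^{-2k}\ge L^{-1/2}$. Run a maximal legal procedure with the following rule.

Whenever a site $x$ with $|x|\ge r$ is selected outside a trial, start a *trial*. Choose $e\in\mathcal E$ with $e\cdot x\ge|x|/\sqrt d$. Fire $x,x+e,x+2e,\ldots$ as long as both particles move in direction $e$, making at most $k$ firings. These firings are legal. With conditional probability $(2d)^{-2k}$ the pair reaches $x+ke$. That site must later fire, and then $R_n^{\rm out}\ge r+k/\sqrt d$.

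If $R_n^{\rm in}\ge r+1$, then all sites with $r\le|x|<r+1$ fire. There are at least $cL$ of them, so at least $cL/k$ trials take place. The probability that this many trials take place and all fail is at most $\exp(-c\sqrt L/k)$. A union bound over $r$ completes the proof. $\Box$

## 5. Proof of Theorem 1.3

Here $d=1$. Write
$$c_0=\frac1{72\pi},\qquad s=s(x)=L-|x|,\qquad W=c_0s_+^4,\qquad z=u_n-W.$$
The notation $a\lesssim b$ means that $|a|\le\lambda^Cb$ w.o.p., uniformly in the sites concerned. Theorem 1.1 gives
$$z\lesssim L^{1/2}(s_++L^{1/2})^3\lesssim L^{7/2}.\tag{5.1}$$
By Hoeffding's inequality, for $|x|\le3L$, $k\le n^2$ and $j=1,2$,
$$\#\{i\le k:X_i^{(j)}(x)=1\}-k/2\lesssim\sqrt k.\tag{5.2}$$

### 5.1. The linearized equation

Let $I=\{x:s(x)\ge L^{23/24}\}$, so that $\sum_Is^{-2}\le CL^{-23/24}$. For a function $f$ on $I$, let $\|f\|$ be the maximum of $|\sum_Jf|$ over intervals $J\subset I$.

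We freeze the odometer at
$$v^-=\big\lfloor(W^{1/4}-C\lambda^2L^{1/2})_+^4\big\rfloor,$$
which is at most $u_n$ w.o.p. Consider the procedure that first fires each site $x$ exactly $v^-(x)$ times, legally or not, and then makes legal firings as long as possible. On $\{v^-\le u_n\}$, Lemma 3.1 shows that it stops at an odometer $u'\le u_n$. Since $p^{u'}\le0$, the same lemma gives $u'=u_n$.

Let $t_0=\sum v^-$ and $k_x=U_{t_0}(x)$. Both are deterministic. Let $\tau$ be the final time, and put $U=U_\tau$. On $I$ we have $k_x\asymp s^4$ and $0\le U(x)-k_x\lesssim L^{7/2}$.

Put $\Xi^v=\Delta v+n\delta_0-p^v$. For deterministic $v$, (1.1) shows that $\Xi^v(x)$ is the maximum of two centred sums of Bernoulli variables, taken from the stacks at $x\pm1$. By (1.4), $E\,\Xi^{v^-}(x)=m(k_x)$. The frozen field
$$\zeta(x)=\Xi^{v^-}(x)-m(k_x),\qquad x\in I,$$
is therefore centred, 2-dependent, and sub-Gaussian on the scale $s^2$. For deterministic $\phi$ it follows that
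$$\sum_I\phi\zeta\lesssim\Big(\sum_I\phi^2s^4\Big)^{1/2}.\tag{5.3}$$
The $L^4$ norm of the left side is at most a constant times the right side. In particular $\|\zeta\|\lesssim L^{5/2}$.

Subtracting (1.4) at times $\tau$ and $t_0$, we obtain
$$\Delta u_n+n\delta_0=m(U)+\zeta+F-(M_\tau-M_{t_0}),$$
where
$$F(x)=\gamma\xi_x(U(x))-\gamma\xi_x(k_x)-m(U(x))+m(k_x).$$
Lemma 3.2 gives $\|M_\tau-M_{t_0}\|\lesssim L^{9/4}$. By (5.2), $U/2-u_n=\Xi^{u_n}-n\delta_0\lesssim L^3$. Hence (3.1) and Taylor's formula give
$$m(U)-\kappa\sqrt W-3s^{-2}z\lesssim L^3s^{-2}+L^7s^{-6}\qquad\text{on }I.$$
The right side sums to $O(L^{53/24})$. Also $\Delta W+n\delta_0=\kappa\sqrt W+O(1+L\delta_0)$ on $I$. Thus
$$\Delta z-3s^{-2}z=\zeta+F+F_1\quad\text{on }I,\qquad\|F_1\|\lesssim L^{9/4}.\tag{5.4}$$

The term $F$ is the error caused by the random clocks. Suppose that $k_x\le k_x'\le U(x)\le k_x''$ on an interval $J$. Suppose also that $k',k''$ are taken from a fixed family of polynomially many deterministic sequences, all within $\lambda^CL^{7/2}$ of $k$. Then monotonicity of $\xi_x$, Lemma 3.2 and (3.1) give
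$$\sum_JF\lesssim|J|^{1/2}L^{7/4}+\sum_J(k_x''-k_x')s^{-2}.\tag{5.5}$$

First take $k'=k$ and $k''=k+\lceil\lambda^CL^{7/2}\rceil$. This gives $\|F\|\lesssim L^{61/24}$, and then $\|\Delta z\|\lesssim L^{61/24}$ by (5.4). The average gradient of $z$ over $I$ is $\lesssim L^{5/2}$, by (5.1). So on every edge meeting $I$,
$$z(x+1)-z(x)\lesssim L^{61/24}.\tag{5.6}$$

Next use the family
$$k_x^{(j)}=k_x\vee\big(\lfloor W(x-1)+W(x+1)\rfloor+j\big),\qquad j\in\mathbb Z,\quad|j|\le\lambda^CL^{7/2}.$$
By (5.6), on any interval of length at most $L^{5/6}$ the clock $U$ lies between two members of this family whose indices differ by $\lesssim L^{5/6+61/24}$. Cut a given interval into $O(L^{1/6})$ such pieces and apply (5.5) to each. We obtain
$$\|F\|\lesssim L^{7/3}+L^{5/6+61/24-23/24}\lesssim L^{29/12}.$$
This is of smaller order than the bound $L^{5/2}$ for the frozen field.

### 5.2. The Gaussian limit of the odometer

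The function $\varphi$ solves $\frac12\varphi''=3(1-|a|)^{-2}\varphi$, and $\partial_b\mathcal G(a,b)$ jumps by $-2$ at $b=a$. Put $G_x(y)=L\mathcal G(x/L,y/L)$. The explicit formula gives, with one-sided derivatives where necessary,
$$|G_x^{(j)}(y)|\le C\,\frac{(s(x)\wedge s(y))^3}{(s(x)\vee s(y))^2}\,s(y)^{-j},\qquad0\le j\le3.\tag{5.7}$$
Consequently $(\Delta-3s^{-2})G_x=-\delta_x+O(s^{-2})$ on $I$. Moreover, the supremum and the total variation of $G_x$ are $O(L)$.

Put $s_1=L^{0.99}$, and let $s(x)\ge s_1$. Multiply (5.4) by $G_x$ and sum by parts over $I$. There are three errors.

- The terms $F+F_1$ contribute $\lesssim L\cdot L^{29/12}=L^{41/12}$.
- The discretization contributes $\lesssim\sum_IL^{7/2}s^{-2}\lesssim L^{61/24}$.
- By (5.1), (5.6) and (5.7), the boundary terms are $\lesssim L^{130/24}s_1^{-2}$.

Hence w.o.p.
$$z(x)=-\sum_{y\in I}G_x(y)\zeta(y)+O(L^{3.44}),\qquad s(x)\ge s_1.\tag{5.8}$$
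For $0\le s(x)<s_1$, both $z(x)$ and the sum in (5.8) are $\lesssim L^{1/2}s_1^3=L^{3.47}$, by (5.1), (5.3) and (5.7).

Uniformly on $I$ we have $v^-(y\pm1)/W(y)\to1$ and $W(y)\to\infty$. By the central limit theorem and uniform integrability, the covariances of $\zeta/\sqrt W$ converge uniformly to those of the stationary sequence
$$\tfrac12\max\big(N_{y+1}-N_{y-1},\,N'_{y+1}-N'_{y-1}\big),$$
where the $N_y,N_y'$ are independent standard normal variables.

This sequence is the sum of a telescoping term and $\frac12|\tilde N_y|$. Here the $\tilde N_y$ are standard normal, with correlation $-1/2$ at distance two and zero at all other positive distances. Since $E|\tilde N_0\tilde N_2|=\sqrt3/\pi+1/6$, the sum of the covariances is
$$\frac14\Big[1-\frac2\pi+2\Big(\frac{\sqrt3}\pi+\frac16-\frac2\pi\Big)\Big]=\sigma^2.$$

It follows that
$$B_n(b)=-\frac1{\sigma\sqrt L}\sum_{y\in I,\ y\le bL}\frac{\zeta(y)}{\sqrt{W(y)}},\qquad|b|\le1,$$
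converges weakly to $B$ in the uniform topology. Indeed, the finite-dimensional distributions converge by the central limit theorem for 2-dependent arrays with bounded fourth moments [9], and the fourth moment bound gives tightness.

Define
$$T_\pm=-\frac1{12c_0L^2}\sum_{y\in I}\varphi(\mp y/L)\zeta(y).$$
By (5.3), $T_\pm\lesssim L^{1/2}$. The quantities $-L^{-7/2}\sum_IG_x\zeta$ and $L^{-1/2}T_\pm$ are exactly the integrals (1.3), with $a=x/L$ and with $B_n$ in place of $B$. Their integrands are uniformly Lipschitz in $b$. Integration by parts and the continuous mapping theorem now prove Theorem 1.3 with $T_\pm$ in place of $A_n^\pm-L$.

### 5.3. The extreme particles

By symmetry it suffices to treat the right end. For $x>0$ and $y\le x$ we have $G_x(y)=s(x)^3\varphi(-y/L)/(3L^2)$. For $y>x$ both expressions are $O(s(x)^3s(y)^{-2})$. Thus (5.3) and (5.8) give
$$z(x)-4c_0s(x)^3T_+\lesssim s(x)^{7/2}+L^{3.44},\qquad x>0,\ s(x)\ge s_1.$$
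On the strip $L-3s_1\le x\le L-s_1$, this becomes
$$(u_n(x)/c_0)^{1/4}-(L+T_+-x)\lesssim L^{0.495}.\tag{5.9}$$

Return to the legal procedure of Section 4. Use its barriers with $H=L^{0.496}$, and with $R_\pm$ the integers nearest to $L+T_+\pm H$. These radii are random, but they have only polynomially many possible values in $[L/2,2L]$. So Lemmas 4.1–4.3 apply w.o.p. to all of them at once.

On the strip, $(V_\pm/c_0)^{1/4}=R_\pm-x+O(\lambda L^{0.495})$. By (5.9), $V_-<u_n<V_+$ there.

We now repeat the comparison on the half-line $x\ge L-3s_1$. A first violation of $v_t\le V_+$ on this half-line would occur at some $x_0>L-s_1$. The ball of Lemma 4.2 about $x_0$, with its neighbours, lies in the half-line. So Lemma 4.1(a) excludes the violation. Lemma 4.1(b) then excludes a positive maximum of $V_--H^4-u_n$ over the half-line. Therefore $V_--H^4\le u_n\le V_+$ there.

Lemma 4.3, with $\Gamma=\{x\ge R_++1\}$, shows that $u_n$ vanishes beyond $R_++1+H\lambda^{7/4}$. Hence $A_n^+\le R_++2+H\lambda^{7/4}$.

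For the opposite bound, take $x_1=\lfloor R_--CH\rfloor$, with $C$ so large that $u_n(x_1)\ge H^4$. To the right of $x_1$ we have $u_n=O(H^4)$. Suppose that no particle ends to the right of $x_1$. Then oil crosses each edge $(x,x+1)$, $x\ge x_1$, equally often in both directions. By (5.2), $u_n(x+1)-u_n(x)\lesssim H^2$ for all such $x$. But $u_n$ falls from at least $H^4$ to zero within $O(H\lambda^{7/4})$ steps, which is a contradiction.

Thus $A_n^+>x_1$. We conclude that w.o.p.
$$A_n^\pm=L+T_\pm+O(L^{0.497}),\qquad|T_\pm|\le\lambda^CL^{1/2}.\tag{5.10}$$
Together with Section 5.2, this proves Theorem 1.3. $\Box$
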